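\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,paralist,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}

\title{The general Burnside problem for area-preserving diffeomorphisms of the $2$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent 0cm
\parskip 2mm

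\begin{abstract}
We show that a finitely generated periodic group of area-preserving $C^{1+\alpha}$ diffeomorphisms of the $2$-sphere is finite, with no assumption on its exponent. We also show that a group of smooth area-preserving pseudo-rotations is either virtually abelian or smoothly conjugate to a group of rotations.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{periodic} if each of its elements has finite order. Schur proved that finitely generated periodic linear groups are finite, and Golod showed that this fails for abstract groups. Ghys and Farb asked what happens for groups of transformations of a compact manifold (see~\cite{Fisher,HKR}). For area-preserving diffeomorphisms of the sphere $\Sp$, Hurtado, Kocsard and Rodr\'iguez-Hertz~\cite{HKR} proved finiteness when the orders of the elements are bounded. We settle the general case. Throughout, $0<\alpha\leq 1$.

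\begin{thmi}\label{thm:main}
Let $G$ be a finitely generated group of area-preserving $C^{1+\alpha}$ diffeomorphisms of $\Sp$. If every element of $G$ has finite order, then $G$ is finite.
\end{thmi}

Guelman and Liousse treated measure-preserving homeomorphisms of the torus~\cite{GL1} and homeomorphisms of orientable surfaces of higher genus~\cite{GL2}. Lifting to the orientation cover where necessary, we thus have the answer for all closed surfaces.

\begin{corollary}
Every finitely generated periodic group of area-preserving $C^{1+\alpha}$ diffeomorphisms of a closed connected surface is finite.
\end{corollary}

Write $\D^r$ for the group of $C^r$ diffeomorphisms of $\Sp$ which preserve area and orientation. We call $f\in\D^1$ a \emph{pseudo-rotation} if each nontrivial power of $f$ has at most two fixed points. This includes the elements of finite order. A pseudo-rotation has a rotation angle $\theta(f)\in[0,\pi]$, recalled in Section~\ref{sec:angles}. H\"older's theorem says that the rotation number embeds any group acting freely on the circle into $\SO(2)$. Our second result is a two-dimensional version, in which $G$ need not be finitely generated.

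\begin{thmi}\label{thm:pseudo}
Let $G\leq\D^{1+\alpha}$, and suppose that each nontrivial element of $G$ has at most two fixed points.
\begin{compactenum}
\item There is an injective homomorphism $G\to\SO(3)$ which preserves rotation angles.
\item If $G\leq\D^\infty$ and $G$ is not virtually abelian, then $G$ is conjugate to a subgroup of $\SO(3)$ by a $C^\infty$ diffeomorphism.
\end{compactenum}
\end{thmi}

\begin{rmk}
Virtually abelian groups must be excluded in (2), since Anosov and Katok~\cite{AK} constructed smooth pseudo-rotations which are ergodic for the area. For groups whose generators are already close to rotations, (2) is a consequence of the theorem of Dolgopyat and Krikorian~\cite{DK} together with Proposition~\ref{prop:hyp} below. We prove (2) by reducing to that case.
\end{rmk}

Franks and Handel~\cite{FH} studied the conjectural Tits Alternative for groups of real-analytic area-preserving diffeomorphisms of $\Sp$. They proved that such a group, if it preserves orientation, is virtually abelian or has a nonabelian free subgroup as soon as it contains an element of infinite order with zero entropy and at least three periodic points. An orientation-preserving group of zero entropy maps with no such element consists of pseudo-rotations. So Theorem~\ref{thm:pseudo}(1) and Tits' theorem~\cite{Tits} complete the zero entropy case.

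\begin{corollary}
Let $G$ be a group of real-analytic area-preserving diffeomorphisms of $\Sp$, all of zero topological entropy. Then $G$ is virtually abelian or contains a nonabelian free group.
\end{corollary}

Both theorems come from the following local-to-global statement. A fixed point $p$ of $g$ is \emph{hyperbolic} if $D_pg$ has no eigenvalue of modulus $1$.

\begin{thmi}\label{thm:limit}
Let $G\leq\D^{1+\alpha}$ be finitely generated, and suppose that no element of $G$ has a hyperbolic fixed point. Then there are a homomorphism $\rho:G\to\SO(3)$ and homeomorphisms $\phi_n$ of $\Sp$ such that $\phi_ng\phi_n^{-1}\to\rho(g)$ uniformly, for each $g\in G$. Moreover, every nontrivial finitely generated subgroup of $\ker\rho$ surjects onto $\Z$.
\end{thmi}

Several partial results towards Theorem~\ref{thm:main} are known. Guelman and Liousse~\cite{GL2} proved finiteness for periodic groups of $C^1$ diffeomorphisms of $\Sp$ which have a finite orbit or bounded even exponent, and Conejeros~\cite{Conejeros} proved it for $2$-groups of homeomorphisms of bounded exponent. To our knowledge, the strongest earlier result in the area-preserving case is the one mentioned above.

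\begin{thm}[\cite{HKR}]\label{HKR}
A finitely generated group of area-preserving $C^\infty$ diffeomorphisms of $\Sp$ which has bounded exponent is finite.
\end{thm}

\begin{rmk}
We owe two steps to~\cite{HKR}: the use of Pesin theory to show that derivatives grow subexponentially, and the uniformisation of almost invariant metrics to obtain a limiting M\"obius action. To produce such metrics, \cite{HKR} first shows that $G$ itself grows subexponentially, which uses the bound on the exponent. We replace sums over $G$ by a weighted supremum, in the manner of Rota and Strang~\cite{RS}, followed by the Binet--Legendre construction~\cite{MT}. This needs no information on the growth of $G$. That is essential for Theorem~\ref{thm:pseudo}, where $G$ may be free.
\end{rmk}

One step of our proof draws on the fixed point theorem of Schillewaert, Struyve and Thomas~\cite{SST} for affine buildings, which extends Serre's theorem for trees~\cite{Serre}. They show that, as seen from a point of closest approach, a group either fixes a direction leading closer still or has an element moving a direction far away. In the second case a Busemann function increases by a definite amount at each step of a periodic product, and this product is hyperbolic. We regard $G$ as acting on the space of conformal structures on $\Sp$, which is nonpositively curved. It is infinite-dimensional, so fixed point theorems such as that of Hou, Izeki, Ji, Karlsson and Wu~\cite{HIJKW} do not apply.

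A similar Busemann function estimate appears in the hyperbolic planes formed by the conformal structures at single points, when we show that $G$ almost fixes a conformal structure (Sections~\ref{sec:busemann} and~\ref{sec:almost}). We use the closest-point argument in hyperbolic $3$-space, to keep the uniformised actions from degenerating (Section~\ref{sec:limit}). The local lemmas for these steps are in Section~\ref{sec:local}. In Section~\ref{sec:pseudo} we prove Theorem~\ref{thm:pseudo}. For part (2), we build an almost equivariant moment map out of elements of $G$ with very small rotation angle.

We assume the basic theory of quasiconformal maps, as in Lehto--Virtanen~\cite{LV}. We identify the unit sphere $\Sp\subset\R^3$ with $\C\cup\{\infty\}$. By Moser's theorem we may take the invariant area form to be the round one.

\section{Local lemmas}\label{sec:local}

The first lemma is the standard final step of Katok's closing argument~\cite{Katok}. Give $\R^2$ the maximum norm, and let $Q=[-1,1]^2$.

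\begin{lemma}\label{lem:cone}
Let $\lambda>1$ and $0<\kappa<1-\lambda^{-1}$. For $i\in\Z/m\Z$, let $F_i=\diag(a_i,b_i)+h_i$ be a $C^1$ map $Q\to\R^2$ with $|a_i|\geq\lambda$, $|b_i|\leq\lambda^{-1}$ and $|h_i|,\|Dh_i\|\leq\kappa$. Then there are points $u_i$ in the interior of $Q$ such that $F_i(u_i)=u_{i+1}$ for all $i$, and $DF_{m-1}(u_{m-1})\cdots DF_0(u_0)$ has spectral radius greater than~$1$.
\end{lemma}

\begin{proof}
Write $u_i=(\xi_i,\zeta_i)$ and $h_i=(h_i^1,h_i^2)$. The equations to be solved are
\[
\xi_i=a_i^{-1}\big(\xi_{i+1}-h_i^1(u_i)\big),\qquad \zeta_{i+1}=b_i\zeta_i+h_i^2(u_i).
\]
The right-hand sides have modulus at most $\lambda^{-1}+\kappa<1$ on $Q^m$, so Brouwer's fixed point theorem gives a solution.

Suppose $v=(v_1,v_2)\neq0$ satisfies $|v_2|\leq|v_1|$, and let $w=DF_i(u_i)v$. Then $|w_1|\geq(\lambda-\kappa)|v|$ and $|w_2|\leq|v|$, where $\lambda-\kappa>1$. Thus $w$ lies in the same cone as $v$, and
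\begin{equation}\label{eq:busemann}
\log|w|-\log|v|\geq\log(\lambda-\kappa)>0.
\end{equation}
Iterating around the cycle shows that the spectral radius is at least $(\lambda-\kappa)^m$.
\end{proof}

\begin{rmk}
The Euclidean norms of determinant one on $\R^2$ form a hyperbolic plane. Up to scale, its Busemann functions are the logarithms of the lengths of fixed vectors. So \eqref{eq:busemann} plays the part of the estimate on Busemann functions in~\cite{SST}.
\end{rmk}

Next let $V$ be a plane with an area form, and let $\N$ be a norm on $V$ with unit ball $B$. The formula $q_\N(\xi)=\int_B\xi(v)^2\,dv$ defines a positive definite quadratic form on $V^*$. Denote the dual Euclidean norm on $V$ by $|\cdot|_\N$. It depends continuously on $\N$.

\begin{lemma}\label{lem:ellipse}
Let $A:(V,\N)\to(V',\N')$ be an area-preserving linear map which is $e^{\varepsilon}$-bi-Lipschitz. Then $A$ is $e^{2\varepsilon}$-bi-Lipschitz for $|\cdot|_\N$ and $|\cdot|_{\N'}$.
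\end{lemma}

\begin{proof}
We have $e^{-\varepsilon}B'\subseteq AB\subseteq e^{\varepsilon}B'$. Also $q_\N(\xi\circ A)=\int_{AB}\xi^2$ and $\int_{tB'}\xi^2=t^4q_{\N'}(\xi)$. Hence $q_\N(\xi\circ A)/q_{\N'}(\xi)$ lies between $e^{-4\varepsilon}$ and $e^{4\varepsilon}$. Now take square roots and dualise.
\end{proof}

For a quasiconformal homeomorphism $f$ of $\Sp$, let $M(f)\in\operatorname{SL}_2(\C)$ represent the M\"obius map which agrees with $f$ at $0$, $1$ and $\infty$. It is defined up to sign. Call a sequence $(f_n)$ \emph{asymptotically conformal} if its dilatations tend to $1$. By the compactness of normalised quasiconformal maps, such a sequence satisfies
\begin{equation}\label{eq:factor}
f_n=M(f_n)\circ h_n,\qquad\text{where }h_n\to\id\text{ uniformly.}
\end{equation}
We say that it \emph{degenerates to} $Z$ if $\|M(f_n)\|\to\infty$ and $M(f_n)/\|M(f_n)\|\to Z$. The matrix $Z$ then has rank one.

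\begin{lemma}\label{lem:local}
Consider finitely many asymptotically conformal sequences, each degenerating to some matrix. Then at least one of the following holds:
\begin{compactenum}
\item For two of the sequences $(f_n)$ and $(f_n')$, possibly equal, $f_nf_n'$ maps some closed disc into its interior for all large $n$.
\item The limit matrices are all nilpotent, and they have the same kernel.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $a,b\in\Sp=\mathbb{P}^1(\C)$ be the image and the kernel of the limit matrix of $(f_n)$. By \eqref{eq:factor}, $f_n\to a$ uniformly on compact sets not containing $b$. Define $a',b'$ likewise for $(f_n')$. If $a\neq b'$ and $a'\neq b$, then (1) holds for a small disc centred at $a$. So assume that for every pair we have $a=b'$ or $a'=b$. Taking the two sequences to be equal gives $a=b$ for each of them. Taking them to be arbitrary then gives $a=a'$. This is (2).
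\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:limit}}\label{sec:proof}

Let $G\leq\D^{1+\alpha}$ have a finite generating set $S$ with $1\in S=S^{-1}$. Write $|g|$ for word length, and put $\|Dg\|=\max_x\|D_xg\|$.

\subsection{Construction of a hyperbolic element}\label{sec:busemann}

By subadditivity, the limit
\[
\chi_0=\lim_{n\to\infty}\frac1n\max_{|g|\leq n}\log\|Dg\|
\]
exists. The next result is essentially in~\cite{HKR}, and rests on~\cite{Katok}. We include a proof in the generality we need.

\begin{prop}\label{prop:hyp}
If $\chi_0>0$, then some element of $G$ has a hyperbolic fixed point.
\end{prop}

\begin{proof}
Define $\T$ on $S^\Z\times\Sp$ by $\T(\omega,x)=(\sigma\omega,\omega_0x)$, where $\sigma$ is the shift. Extend $\T$ to pairs $(\omega,v)$ with $v$ a unit tangent vector, using the normalised derivative. For each $n$ there is an orbit segment of length $n$ on which the continuous function $\log|D\omega_0\,v|$ has average at least $\chi_0$. A limit of the corresponding empirical measures has an ergodic component for which this function has positive integral. Its projection is an ergodic $\T$-invariant measure with a positive Lyapunov exponent $\chi$. Since area is preserved, the other exponent is $-\chi$.

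Fix $\eta>0$ with $\eta+3\eta/\alpha\leq\chi/2$. By the Oseledets--Pesin reduction theorem and the tempering kernel lemma~\cite[Section S.2]{KM}, for almost every $z=(\omega,x)$ there are a linear isomorphism $C_z:\R^2\to T_x\Sp$ and a number $\ell_z\geq1$, measurable in $z$, such that
\[
\|C_z^{\pm1}\|\leq\ell_z,\qquad e^{-\eta}\leq\ell_{\T z}/\ell_z\leq e^\eta,\qquad C_{\T z}^{-1}\,D_x\omega_0\,C_z=\diag(a_z,b_z),
\]
where $\log|a_z|$ and $-\log|b_z|$ are within $\eta$ of $\chi$. For a small constant $c>0$, put
\[
r_z=c\,\ell_z^{-3/\alpha},\qquad\Psi_z(u)=\exp_x(r_zC_zu),\qquad F_z=\Psi_{\T z}^{-1}\circ\omega_0\circ\Psi_z:Q\to\R^2.
\]
Let $\lambda=e^{\chi/2}$ and fix $\kappa$ as in Lemma~\ref{lem:cone}. Then $F_z(0)=0$, and $DF_z(0)$ is diagonal, with first entry of modulus in $[\lambda,\lambda^3]$ and second entry of modulus at most $\lambda^{-1}$. The derivatives of the generators are $\alpha$-H\"older. So for $u\in Q$, and a constant $C$ independent of $z$ and $c$,
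\[
\|DF_z(u)-DF_z(0)\|\leq C\ell_z^2(r_z\ell_z)^\alpha=Cc^\alpha\ell_z^{\alpha-1}\leq Cc^\alpha.
\]
Choose $c$ so small that this is at most $\kappa/2$, and that every $\Psi_z$ is an embedding on $(\lambda^3+2)Q$.

The map $z\mapsto(x,r_zC_z)$ is measurable, with values in the frame bundle of $\Sp$. By Poincar\'e recurrence we can fix $z$ such that, along some sequence of integers $m$, its value at $\T^mz$ tends to its value at $z$. Along this sequence $\Psi_z^{-1}\Psi_{\T^mz}\to\id$ in $C^1$ on $(\lambda^3+1)Q$. So for a suitable $m$, Lemma~\ref{lem:cone} applies to the cycle
\[
F_z,\quad F_{\T z},\quad\dots,\quad F_{\T^{m-2}z},\quad(\Psi_z^{-1}\Psi_{\T^mz})\circ F_{\T^{m-1}z}.
\]
Hence $g=\omega_{m-1}\cdots\omega_0$ fixes $p=\Psi_z(u_0)$, and $D_pg$ has spectral radius greater than $1$. As $\det D_pg=1$, the point $p$ is hyperbolic.
\end{proof}

For the rest of Section~\ref{sec:proof} we assume that no element of $G$ has a hyperbolic fixed point. Thus $\chi_0=0$.

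\subsection{Almost fixed conformal structures}\label{sec:almost}

\begin{lemma}\label{lem:almost}
For each $\varepsilon>0$ there is a quasiconformal homeomorphism $\phi$ of $\Sp$ such that $\phi s\phi^{-1}$ is $e^{4\varepsilon}$-quasiconformal for all $s\in S$.
\end{lemma}

\begin{proof}
For $v\in T_x\Sp$, define
\[
\N_x(v)=\sup_{g\in G}e^{-\varepsilon|g|}\,|D_xg\,v|.
\]
Since $\chi_0=0$, all but finitely many $g$ satisfy $e^{-\varepsilon|g|}\|Dg\|<1$. These do not affect the supremum, because $g=1$ contributes $|v|$. So $\N_x$ is a norm which depends continuously on $x$. As $|gs|$ and $|g|$ differ by at most $1$, the map $D_xs$ is $e^\varepsilon$-bi-Lipschitz from $\N_x$ to $\N_{sx}$.

By Lemma~\ref{lem:ellipse}, each $s\in S$ is $e^{2\varepsilon}$-bi-Lipschitz for the continuous Riemannian metric $|\cdot|_{\N_x}$. The measurable Riemann mapping theorem gives a quasiconformal map $\phi$ taking the conformal class of this metric to the standard one, and this $\phi$ is as required.
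\end{proof}

\subsection{The limit action}\label{sec:limit}

Let $\phi_n$ be given by Lemma~\ref{lem:almost} with $\varepsilon=1/n$, and write $g_n=\phi_ng\phi_n^{-1}$. Then $(g_n)$ is asymptotically conformal for every $g\in G$. This remains so if we compose the $\phi_n$ with M\"obius maps. No $g_n$ maps a closed disc into its interior, because $g$ preserves area.

\begin{prop}\label{prop:limit}
After composing the $\phi_n$ with M\"obius maps and passing to a subsequence, there is a homomorphism $\rho:G\to\SO(3)$ such that $g_n\to\rho(g)$ uniformly for all $g\in G$.
\end{prop}

\begin{proof}
Put $L(\phi)=\max_{s\in S}\|M(\phi s\phi^{-1})\|\geq1$. We may arrange that
\begin{equation}\label{eq:min}
L(\phi_n)\leq2L(P\phi_n)\quad\text{for every M\"obius map }P.
\end{equation}
We claim that $L(\phi_n)$ is bounded. If not, pass to a subsequence on which $L(\phi_n)\to\infty$ and, for each $s\in S$, either $M(s_n)$ is bounded or $(s_n)$ degenerates to a matrix $Z_s$. Case (1) of Lemma~\ref{lem:local} cannot occur, so the $Z_s$ are nilpotent with a common kernel. In a suitable basis they are all strictly upper triangular. Hence there is $P\in\operatorname{SL}_2(\C)$ with $PZ_sP^{-1}=\frac14Z_s$ for all such $s$.

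Write $s_n=M(s_n)h_n$ as in \eqref{eq:factor}. Up to sign,
\[
M(Ps_nP^{-1})=PM(s_n)P^{-1}\cdot M(Ph_nP^{-1}),
\]
and the last factor tends to the identity. So $\|M(Ps_nP^{-1})\|$ equals $(\frac14+o(1))\|M(s_n)\|$ for the degenerating generators, and is bounded for the others. This contradicts \eqref{eq:min}, proving the claim.

By \eqref{eq:factor}, along a subsequence each $s_n$ converges uniformly to a M\"obius map. Then so does each $g_n$, and the limit is a homomorphism $\rho:G\to\operatorname{PSL}_2(\C)$. A loxodromic element maps a closed disc into its interior, and so does every homeomorphism close to it. Therefore $\rho(G)$ has no loxodromic element. By the classification of elementary groups~\cite[Section 5.1]{Beardon}, we may conjugate $\rho(G)$ into $\SO(3)$ or into the group of maps $z\mapsto uz+c$ with $|u|=1$.

In the latter case, the conjugates of $\rho$ by $z\mapsto z/k$ converge, as $k\to\infty$, to a homomorphism into the rotations $z\mapsto uz$. A diagonal argument replaces $\rho$ by this limit.
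\end{proof}

\subsection{End of proof}

The statement about the kernel follows from a quasiconformal version of Thurston's stability argument~\cite{Thurston}.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\rho$ be as in Proposition~\ref{prop:limit}, and let $H\leq\ker\rho$ be nontrivial, with a finite symmetric generating set $S'$. Let $d_n$ be the greatest spherical distance by which some $t_n$ with $t\in S'$ moves a point. Then $0<d_n\to0$. Conjugating by rotations and passing to a subsequence, we may assume that this distance is attained at $0\in\C$ by a fixed $t\in S'$.

For $h\in H$ put $\hat h_n(z)=h_n(d_nz)/d_n$. The spherical length element at $0$ is $2|dz|$. So on any given bounded subset of $\C$, and for large $n$, the map $\hat h_n$ moves points by at most the $S'$-length of $h$. The dilatations of these maps tend to $1$. Along a subsequence, each $\hat h_n$ therefore converges locally uniformly to an entire function at bounded distance from the identity. By Liouville's theorem this is a translation $z\mapsto z+\beta(h)$. Now $\beta:H\to\C$ is a homomorphism and $|\beta(t)|=\frac12$. Hence $\beta(H)$ is a nontrivial free abelian group, and $H$ surjects onto $\Z$.
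\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to a subgroup of index at most $2$, we may assume $G\leq\D^{1+\alpha}$. An element of finite order has no hyperbolic fixed point, so Theorem~\ref{thm:limit} applies. No periodic group surjects onto $\Z$, hence $\rho$ is injective. Thus $G$ is linear, and it is finite by Schur's theorem.
\end{proof}

\begin{rmk}
We do not know whether Theorem~\ref{thm:main} holds without an invariant area form. The obstacle is Proposition~\ref{prop:hyp}. In general the two Lyapunov exponents need not have opposite signs, and one of them may vanish. In that case Lemma~\ref{lem:cone} does not apply.
\end{rmk}

\section{Proof of Theorem~\ref{thm:pseudo}}\label{sec:pseudo}

\subsection{Rotation angles}\label{sec:angles}

An isolated fixed point of an element of $\D^1$ has index at most $1$~\cite{Simon,PS}. By the Lefschetz formula, a pseudo-rotation $f\neq\id$ therefore has exactly two fixed points, both of index $1$. Neither is hyperbolic, since otherwise it would have index $-1$ for $f^2$.

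Let $A$ be the annulus obtained by removing these two points. Let $T$ generate the deck group of its universal cover, and let $F$ be a lift of $f$. Since $f$ is $C^1$, it extends to the closed annulus obtained by blowing up the fixed points. So its angular displacement is bounded. Each ergodic $f$-invariant probability measure $\nu$ on $A$ thus has a rotation number $r(\nu)\in\R$, the mean angular displacement of $F$, measured in full turns.

Let $E$ be a lift of a homeomorphism of $A$, and let $\tB$ be a lift of an open disc $B\subset A$ with $E\tB\cap\tB=\emptyset$. We say that $\tB$ \emph{returns with winding $k$} if $E^n\tB$ meets $T^k\tB$ for some $n\geq1$. We use the following results of Brouwer and Franks.

\begin{thm}[{\cite[Proposition 1.3 and Theorem 2.1]{Franks}}]\label{thm:franks}
Let $E$ be a lift of a homeomorphism of $A$ which is isotopic to the identity, has no wandering points and has no fixed points. Then no disc returns with winding $0$, and there cannot be both a disc returning with positive winding and a disc returning with negative winding.
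\end{thm}

Suppose that $j\geq1$ and $f^j\neq\id$, so that Theorem~\ref{thm:franks} applies to $E=T^{-m}F^j$ for all $m\in\Z$. By Birkhoff's theorem and Poincar\'e recurrence:
\begin{quote}
$(\ast)$\quad if $jr(\nu)\neq m$, then a small disc around a $\nu$-typical point returns under $E$ with winding of the same sign as $jr(\nu)-m$.
\end{quote}
It follows that $r=r(\nu)$ is independent of $\nu$ when $f$ has infinite order. The same holds when $f$ has finite order, as a power of $F$ is then a deck transformation. We define $\theta(f)=2\pi\operatorname{dist}(r,\Z)$, and $\theta(\id)=0$. For a rotation this is the usual angle.

The next estimate is the spherical form of one used by Avila, Fayad, Le Calvez, Xu and Zhang~\cite{AFLXZ} for the disc.

\begin{lemma}\label{lem:disp}
A pseudo-rotation $f$ moves each point by at most $3\|Df\|\,\theta(f)^{1/2}$. In particular, $\theta(f)>0$ if $f\neq\id$.
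\end{lemma}

\begin{proof}
Suppose $d(x,fx)=\beta>0$, and let $B$ be the open disc of radius $\beta/(2\|Df\|)$ centred at $x$. Then $fB\cap B=\emptyset$. Choose $F$ with $|r|=\theta(f)/2\pi$. By Theorem~\ref{thm:franks}, all returns of $\tB$ have nonzero winding of one and the same sign. A $\nu$-typical orbit visits $B$ with frequency $\nu(B)$, so $\nu(B)\leq|r|$. By ergodic decomposition, the normalised area of $B$ is at most $|r|$. This area is at least $\beta^2/(2\pi\|Df\|)^2$, and the result follows.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $g_n$ be pseudo-rotations and $\phi_n$ homeomorphisms such that $f_n=\phi_ng_n\phi_n^{-1}$ converges uniformly to a rotation $R$. Then $\theta(g_n)\to\theta(R)$.
\end{lemma}

\begin{proof}
We may assume $g_n\neq\id$, and we use $\phi_n$ to transfer the notation above to $f_n$. Let $\tau=\theta(R)/2\pi$. Choose integers $j$ and $m$ with $|j\tau-m|<10^{-3}$ and $j$ arbitrarily large. We claim that for large $n$ there are discs $B\subset B'\subset A$, with lifts $\tB\subset\tB'$, and choices of $F$ and $T$ such that
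\begin{equation}\label{eq:return}
F^j\tB\subset T^m\tB'\qquad\text{and}\qquad F^j\tB\cap T^m\tB\neq\emptyset.
\end{equation}
We take $B$ and $B'$ to be concentric, of radii $\frac1{20}$ and $\frac1{10}$.

If $R=\id$, then $m=0$, and we choose $B'$ to miss the fixed points of $f_n$. For large $n$ the discs $f_n^iB$, $0\leq i\leq j$, lie in $B'$ and contain the centre of $B$. So \eqref{eq:return} holds for the lift with $F\tB\subset\tB'$.

If $R\neq\id$, then the poles of $R$ have index $1$, so for large $n$ the two fixed points of $f_n$ lie close to the two poles. A band around the equator is then an essential annulus in $A$. Over this band, $f_n$ has a lift close to the translation by $\tau$. So \eqref{eq:return} holds if $B$ is centred on the equator. This proves the claim.

If $f_n^j=\id$, then \eqref{eq:return} gives $F^j=T^m$ and $jr=m$. Otherwise, \eqref{eq:return} shows that $\tB$ returns with winding $-1$ under $T^{-m-1}F^j$, and with winding $+1$ under $T^{-m+1}F^j$. By $(\ast)$ and Theorem~\ref{thm:franks} we get $|jr-m|\leq1$. In both cases $|r-\tau|\leq2/j$, and $j$ was arbitrarily large.
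\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}(1)]
The elements of $G$ are pseudo-rotations, so they have no hyperbolic fixed points. For each finitely generated $H\leq G$, Theorem~\ref{thm:limit} gives a homomorphism $H\to\SO(3)$, which preserves angles by Lemma~\ref{lem:cont}. By compactness of $\SO(3)^G$, there is an angle-preserving homomorphism $\rho:G\to\SO(3)$. It is injective by Lemma~\ref{lem:disp}.
\end{proof}

\subsection{Reductions}\label{sec:reductions}

Now let $G$ be as in Theorem~\ref{thm:pseudo}(2). A subgroup of $\SO(3)$ which is not virtually abelian is dense and contains a free group of rank $2$~\cite{Tits}. So $G$ contains such a free group $G_0$.

\begin{lemma}
We may assume that $G$ is finitely generated.
\end{lemma}

\begin{proof}
Suppose the result is known in that case. Then each finitely generated group $H$ with $G_0\leq H\leq G$ preserves a smooth metric of curvature $1$. For the metric so obtained for $G_0$, the group $G_0$ is dense in the rotation group. Hence $G_0$ preserves only one metric of curvature $1$, and so all of $G$ preserves it.
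\end{proof}

Let $S$ be a finite symmetric generating set, and let $\rho$ be as in part (1). By Proposition~\ref{prop:hyp} we have $\chi_0=0$. By the chain rule and induction on $r$, the $C^r$ norm of a word of length $n$ is bounded by a polynomial in $n$ and $\max_{|g|\leq n}\|Dg\|$. So for every $r$,
\begin{equation}\label{eq:subexp}
\max_{|g|\leq n}\|g\|_{C^r}=e^{o(n)}.
\end{equation}
We will appeal to the following theorem of Dolgopyat and Krikorian.

\begin{thm}[\cite{DK}; see also \cite{DeWitt}]\label{thm:DK}
Suppose $R_1,\dots,R_m$ generate a dense subgroup of $\SO(3)$. Then $(R_1,\dots,R_m)$ has a $C^\infty$ neighbourhood with the following property. If $(f_1,\dots,f_m)$ lies in it, and the Lyapunov exponents of all stationary measures for random products of the $f_i$ vanish, then a single $C^\infty$ diffeomorphism conjugates all the $f_i$ to rotations.
\end{thm}

By \eqref{eq:subexp}, all such exponents vanish for any smooth conjugate of $S$. So it is enough to prove the following.

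\begin{prop}\label{prop:smooth}
There are $C^\infty$ diffeomorphisms $\psi_n$ of $\Sp$ such that $\psi_ns\psi_n^{-1}\to\rho(s)$ in the $C^\infty$ topology, for all $s\in S$.
\end{prop}

\subsection{Constructions}\label{sec:constructions}

The group $G$ has exponential growth and embeds in the compact $3$-manifold $\SO(3)$. By the pigeonhole principle, there are $c>0$ and, for all large $n$, elements $k_n\in G$ with
\[
|k_n|\leq2n\qquad\text{and}\qquad0<\delta_n:=\theta(k_n)\leq e^{-cn}.
\]
From now on all objects are sequences indexed by $n$, and we drop the index. We regard elements of $G$ as maps $\Sp\to\R^3$. For a sequence $u$ of smooth maps or tensor fields, write $u=O^*(\delta^a)$ if, for every $r$ and every $\varepsilon>0$, we have $\|u\|_{C^r}\leq\delta^{a-\varepsilon}$ for all large $n$. We call $u$ \emph{moderate} if $u=O^*(1)$. By \eqref{eq:subexp}, $k$ is moderate.

We use three elementary facts. First, moderate sequences in $G$ are closed under products and inverses, and composing on the right with one of them preserves $O^*(\delta^a)$. Second, by the interpolation inequalities between $C^r$ norms, a moderate sequence with $\|u\|_{C^0}\leq\delta^{a-o(1)}$ is $O^*(\delta^a)$. Third, if $u$ is moderate and $g=\id+v$ with $v=O^*(\delta^a)$ and $a>0$, then Taylor's formula gives
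\begin{equation}\label{eq:taylor}
u\circ g=u+Du\cdot v+O^*(\delta^{2a}).
\end{equation}
Here $u$ is extended off the sphere so as to be constant on rays.

\begin{lemma}\label{lem:powers}
Let $g$ be a sequence in $G$.
\begin{compactenum}
\item If $g=\id+v$ with $v=O^*(\delta^a)$, and $j=O(\delta^{-b})$ is an integer where $0<b<a$, then $g^j=\id+jv+O^*(\delta^{2a-2b})$.
\item If $g$ is moderate and $\theta(g)=O(\delta^{a_0})$ with $a_0>0$, then $g=\id+O^*(\delta^{a_0})$.
\end{compactenum}
\end{lemma}

\begin{proof}
For (1), we may assume $j>0$, since $g^{-1}=\id-v+O^*(\delta^{2a})$. We have $g^j-\id=\sum_{i<j}v\circ g^i$, and $\|v\circ g^i\|_{C^r}\leq C_r\|v\|_{C^r}$ as long as $\|g^i-\id\|_{C^r}\leq1$. By induction on $i$, it follows that $g^i-\id=O^*(\delta^{a-b})$ uniformly for $i\leq j$. Hence each $v\circ g^i-v$ is $O^*(\delta^{2a-b})$, and summing gives (1).

For (2), put $v=g-\id$. Lemma~\ref{lem:disp} and interpolation give $v=O^*(\delta^{a_0/2})$. Let $a$ be the supremum of the exponents in $[a_0/2,a_0]$ for which $v=O^*(\delta^a)$. It is attained, by the definition of $O^*$. Suppose $a<a_0$. Choose $b$ with $2a-a_0<b<a$, and let $j=\lfloor\delta^{-b}\rfloor$. By (1), $g^j$ is moderate. Its angle is $O(\delta^{a_0-b})$, so Lemma~\ref{lem:disp} gives $g^j-\id=O^*(\delta^{(a_0-b)/2})$. Using (1) again,
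\[
v=O^*(\delta^{(a_0+b)/2})+O^*(\delta^{2a-b}).
\]
Both exponents exceed $a$, a contradiction.
\end{proof}

Identify $\R^3$ with the Lie algebra of $\SO(3)$, so that $e$ acts by $y\mapsto e\times y$. Pass to a subsequence along which the oriented axis of $\rho(k)$ converges. Since $\rho(G)$ is dense, conjugating $k$ by three fixed elements of $G$ gives moderate sequences $k_{(1)},k_{(2)},k_{(3)}$ with $\rho(k_{(i)})=\exp(\delta e_i)$, where the unit vectors $e_1,e_2,e_3$ converge to a basis of $\R^3$.

By Lemma~\ref{lem:powers}(2), the maps $V_i=(k_{(i)}-\id)/\delta$ are moderate. As $k_{(i)}$ preserves the sphere and its area form, the normal component of $V_i$ and the divergence of its tangential component are both $O^*(\delta)$. By the Hodge decomposition on $\Sp$, the map $V_i$ differs by $O^*(\delta)$ from the Hamiltonian vector field of a moderate function $H_i$ of mean zero. Define a moderate map
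\[
\Phi:\Sp\to\R^3\qquad\text{by}\qquad\langle\Phi,e_i\rangle=H_i\quad(i=1,2,3).
\]
For $e\in\R^3$, let $X_e$ be the Hamiltonian vector field of $\langle\Phi,e\rangle$. Thus $X_e$ is linear in $e$, and
\begin{equation}\label{eq:k}
k_{(i)}=\id+\delta X_{e_i}+O^*(\delta^2).
\end{equation}

\begin{lemma}\label{lem:moment}
For every moderate sequence $g$ in $G$ and every bounded sequence $e$ in $\R^3$,
\[
\Phi\circ g=\rho(g)\Phi+O^*(\delta^{1/2})\qquad\text{and}\qquad D\Phi\cdot X_e=e\times\Phi+O^*(\delta^{1/4}).
\]
\end{lemma}

\begin{proof}
Let $t$ be $\delta^{1/2}$ or $\delta^{1/4}$. Choose integers $j_i=O(t/\delta)$ with $\delta\sum_ij_ie_i=te+O(\delta)$, and put $u_e=k_{(1)}^{j_1}k_{(2)}^{j_2}k_{(3)}^{j_3}$. By \eqref{eq:k}, Lemma~\ref{lem:powers}(1) and \eqref{eq:taylor}, and since $\delta\leq t^2$, we have
\begin{equation}\label{eq:u}
u_e=\id+tX_e+O^*(t^2)\qquad\text{and}\qquad\rho(u_e)=\exp(te)+O(t^2).
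\end{equation}

First take $t=\delta^{1/2}$, and let $e'=\rho(g)e$. The sequence $gu_eg^{-1}u_{e'}^{-1}$ is moderate and has angle $O(t^2)$. So it equals $\id+O^*(t^2)$, by Lemma~\ref{lem:powers}(2). Hence $g\circ u_e=u_{e'}\circ g+O^*(t^2)$. Expanding both sides by \eqref{eq:u} and dividing by $t$ gives
\[
g_*X_e=X_{e'}+O^*(t).
\]
The two vector fields here have Hamiltonians $\langle\Phi\circ g^{-1},e\rangle$ and $\langle\Phi,\rho(g)e\rangle$. Both have mean zero, so they differ by $O^*(t)$. Letting $e$ run over a basis proves the first formula.

Now take $t=\delta^{1/4}$, and apply the first formula to $g=u_e$. By \eqref{eq:taylor} and \eqref{eq:u} it reads
\[
\Phi+t\,D\Phi\cdot X_e=\Phi+t\,e\times\Phi+O^*(t^2),
\]
which gives the second formula.
\end{proof}

\subsection{End of proof of Proposition~\ref{prop:smooth}}

Let $m_0=\max|\Phi|$. We first show that $m_0\geq\delta^{o(1)}$. Otherwise, along a subsequence $m_0\leq\delta^\eta$ for some $\eta\in(0,1)$. Then $\Phi=O^*(\delta^\eta)$ by interpolation, so $k_{(1)}=\id+O^*(\delta^{1+\eta})$ by \eqref{eq:k}. For $j=\lfloor1/\delta\rfloor$, the maps $k_{(1)}^j$ then tend uniformly to the identity while their angles tend to $1$. This contradicts Lemma~\ref{lem:cont}.

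Let $x$ be a point with $|\Phi(x)|\geq m_0/2$. For $e$ orthogonal to $\Phi(x)$ and $n$ large, Lemma~\ref{lem:moment} gives $|D\Phi\cdot X_e(x)|\geq m_0|e|/4$. So $e\mapsto X_e(x)$ is an isomorphism from $\Phi(x)^\perp$ to $T_x\Sp$. As $\Phi$ is moderate, this isomorphism and its inverse have norm at most $\delta^{-o(1)}$. Therefore, by Lemma~\ref{lem:moment} again, for every unit vector $v\in T_x\Sp$:
\begin{compactitem}
\item the component of $D\Phi\cdot v$ along $\Phi(x)$ has length at most $\delta^{1/4-o(1)}$; and
\item the component of $D\Phi\cdot v$ orthogonal to $\Phi(x)$ has length at least $\delta^{o(1)}$.
\end{compactitem}
These bounds are uniform in $x$.

The first bound says that the gradient of $|\Phi|$ is $o(m_0)$ wherever $|\Phi|\geq m_0/2$. Moving along geodesics from a point where $|\Phi|=m_0$, we find that $|\Phi|\geq m_0/2$ everywhere. So $\psi=\Phi/|\Phi|$ is a moderate map $\Sp\to\Sp$. By the second bound, $\psi$ is a local diffeomorphism with $\|(D\psi)^{-1}\|\leq\delta^{-o(1)}$. Since $\Sp$ is compact and simply connected, $\psi$ is a diffeomorphism, and its inverse is moderate.

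For $s\in S$, Lemma~\ref{lem:moment} now gives $\psi\circ s=\rho(s)\psi+O^*(\delta^{1/2})$. Hence
\[
\psi s\psi^{-1}=\rho(s)+O^*(\delta^{1/2}).
\]
This proves Proposition~\ref{prop:smooth}, and with it Theorem~\ref{thm:pseudo}(2). \qed

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc., 23 (1970).

\bibitem{AFLXZ} A.~Avila, B.~Fayad, P.~Le~Calvez, D.~Xu and Z.~Zhang, \emph{On mixing diffeomorphisms of the disc}, Invent. Math., 220 (2020).

\bibitem{Beardon} A.~F. Beardon, \emph{The geometry of discrete groups}, Springer, 1983.

\bibitem{Conejeros} J.~Conejeros, \emph{On periodic groups of homeomorphisms of the $2$-dimensional sphere}, Algebr. Geom. Topol., 18 (2018).

\bibitem{DeWitt} J.~DeWitt, \emph{Simultaneous linearization of diffeomorphisms of isotropic manifolds}, J. Eur. Math. Soc., 26 (2024).

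\bibitem{DK} D.~Dolgopyat and R.~Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J., 136 (2007).

\bibitem{Fisher} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem{Franks} J.~Franks, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. (2), 128 (1988).

\bibitem{FH} J.~Franks and M.~Handel, \emph{Some virtually abelian subgroups of the group of analytic symplectic diffeomorphisms of a surface}, J. Mod. Dyn., 7 (2013).

\bibitem{GL1} N.~Guelman and I.~Liousse, \emph{Burnside problem for measure preserving groups and for $2$-groups of toral homeomorphisms}, Geom. Dedicata, 168 (2014).

\bibitem{GL2} N.~Guelman and I.~Liousse, \emph{Burnside problem for groups of homeomorphisms of compact surfaces}, Bull. Braz. Math. Soc., 48 (2017).

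\bibitem{HIJKW} J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson and Y.~Wu, \emph{Torsion subgroups and fixed-point rigidity in $\CAT(0)$ geometry}, arXiv:2603.26158.

\bibitem{HKR} S.~Hurtado, A.~Kocsard and F.~Rodr\'iguez-Hertz, \emph{The Burnside problem for $\mathrm{Diff}_\omega(\Sp)$}, Duke Math. J., 169 (2020).

\bibitem{Katok} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci., 51 (1980).

\bibitem{KM} A.~Katok and L.~Mendoza, \emph{Dynamical systems with nonuniformly hyperbolic behavior}, supplement to A.~Katok and B.~Hasselblatt, Introduction to the modern theory of dynamical systems, Cambridge Univ. Press, 1995.

\bibitem{LV} O.~Lehto and K.~I. Virtanen, \emph{Quasiconformal mappings in the plane}, 2nd ed., Springer, 1973.

\bibitem{MT} V.~S. Matveev and M.~Troyanov, \emph{The Binet--Legendre metric in Finsler geometry}, Geom. Topol., 16 (2012).

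\bibitem{PS} S.~Pelikan and E.~E. Slaminka, \emph{A bound for the fixed point index of area-preserving homeomorphisms of two-manifolds}, Ergodic Theory Dynam. Systems, 7 (1987).

\bibitem{RS} G.-C. Rota and G.~Strang, \emph{A note on the joint spectral radius}, Indag. Math., 22 (1960).

\bibitem{SST} J.~Schillewaert, K.~Struyve and A.~Thomas, \emph{Fixed points for group actions on $2$-dimensional affine buildings}, arXiv:2003.00681.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Simon} C.~P. Simon, \emph{A bound for the fixed-point index of an area-preserving map with applications to mechanics}, Invent. Math., 26 (1974).

\bibitem{Thurston} W.~P. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology, 13 (1974).

\bibitem{Tits} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra, 20 (1972).

\end{thebibliography}

\end{document}
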